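# Exponential growth of the vorticity gradient for compactly supported planar Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $k$ we construct a compactly supported $C^k$ vorticity on $\mathbb R^2$ whose Euler evolution has exponentially growing gradient at all large times. The rate does not depend on $k$. We also construct integrable $C^\infty$ vorticities whose gradient exceeds any prescribed subexponential rate at all large times.

## 1. Introduction

We identify $\mathbb R^2$ with $\mathbb C$ and consider
$$\partial_t\omega+\nabla^\perp N\omega\cdot\nabla\omega=0,\qquad N\omega=\tfrac1{2\pi}\log|\cdot|*\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1).\tag{1.1}$$

### Known results

The norm $\|\nabla\omega(t)\|_\infty$ grows at most double exponentially. This rate is attained in the disc (Kiselev–Šverák [KS]) and in the half-plane (Zlatoš [Z2]). Without a boundary, the best lower bounds are the following.

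- **Compact support in $\mathbb R^2$.** Choi and Jeong [CJ] found $C_c^\infty$ data with $\|\nabla\omega\|_{L^p}\gtrsim t$, $\|\omega\|_{C^\alpha}\gtrsim t^\alpha$, and support of diameter $\gtrsim t$. Jeong, Yao and Zhou [JYZ] obtained $\int_0^\infty\|\nabla\omega\|_\infty^{-1}dt<\infty$, and hence growth faster than $t\log t$ along a sequence.
- **Integrable vorticity in $\mathbb R^2$.** Chen and Zhang [CZ] found smooth finite-energy data, without compact support, whose gradient exceeds any given rate $e^{o(t)}$ along a sequence. At all large times they obtain $\log\|\nabla\omega\|_\infty\gg t/\log_*t$, where $\log_*$ is the iterated logarithm. They point out that their method does not give $e^{ct}$. They also construct a double exponential example, whose vorticity is not integrable and whose velocity is unbounded.
- **The torus.** Denisov [D] proved superlinear growth for smooth data. Zlatoš [Z1] proved exponential growth for $C^{1,\alpha}$ data, $\alpha<1$, using the failure of $C^2$ regularity at one point.

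### New results

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. For every $k\ge1$ there are $\omega_0\in C^k_c(\mathbb R^2)$ with $\|\omega_0\|_\infty=1$, and constants $c_k,t_k>0$, such that the solution of (1.1) satisfies, for all $t\ge t_k$,*
$$\|\nabla\omega(t)\|_{L^\infty}\ge c_ke^{ct}.$$
*More generally, for $1\le p\le\infty$ and $0<\alpha\le1$,*
$$\|\nabla\omega(t)\|_{L^p}\ge c_k\max\{t,\;e^{c(1-1/p)t}\},\qquad \|\omega(t)\|_{C^\alpha}\ge c_ke^{c\alpha t},$$
*and a connected component of $\operatorname{supp}\omega(t)$ has diameter at least $c_kt$.*

**Corollary 2.** *Let $\gamma\ge0$ satisfy $\gamma(t)/t\to0$. There is $\omega_0\in L^1\cap\bigcap_nH^n(\mathbb R^2)$ such that $\|\nabla\omega(t)\|_\infty\ge e^{\gamma(t)}$ for all large $t$.*

In each class $C^k_c$, Theorem 1 replaces the linear and superlinear rates of [CJ, JYZ] by an exponential one. To my knowledge it is the first exponential lower bound on the gradient for integrable $C^2$ vorticity in the plane. The growth does not come from roughness. The part of the vorticity whose gradient grows starts as a sum of $C^\infty$ bumps, and the rest stays bounded in $C^k$ for all time. Corollary 2 replaces the all-time rate $t/\log_*t$ of [CZ] by an arbitrary $o(t)$.

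**What is not proved.** The datum in Theorem 1 depends on $k$, whereas the data in [CJ, JYZ] are $C^\infty$. Exponential growth for a single $C_c^\infty$ datum remains open. Our data also have a small nonzero circulation, so their velocity is bounded and decays but is not in $L^2$.

### Method

We send $m$ vortex pairs radially outward, and call their vortices the *cores*. Each pair carries an oval of fluid with a hyperbolic stagnation point at its front. There we place a small positive bump, the *tracer*, which is stretched exponentially. Three facts keep this picture valid forever.

1. The interaction between the pairs makes each oval shrink at a rate $t^{-3}$. Tracer that leaves the front is therefore ejected at the rear and never returns.
2. The ejected tracer may evolve in a complicated way, but it is positive and $m$-fold symmetric. The pairs therefore see it as a point vortex, up to an error $t^{-m/2}$. Solving for the cores backward from $t=\infty$ converts this decay into regularity.
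3. Vorticity confined to a thin filament induces a velocity that is Lipschitz above the filament's thickness. This removes the usual logarithmic loss.

The backward construction of receding vortex pairs follows Dávila, del Pino, Musso and Parmeshwar [DDMP]. We also use level curves as unknowns as in [CCG], high-order expansions in the spirit of [DG], Arnold's quadratic form [A], Melnikov's integral [Me], and the symmetrization behind the confinement results [Ma, ISG]. Corollary 2 uses remote placement as in [CZ].

### Conventions

We use freely the classical theory on finite time intervals [MB]: existence, uniqueness, propagation of regularity and continuous dependence, also with an additional regular divergence-free velocity.

Parameters are chosen in the order
$$\varepsilon,\quad s=\max(k+1,15),\quad K,\quad m=2K,\quad R=20m+5,\quad \Gamma_0,\quad\rho,\quad T_0,\quad a,\quad T.$$
Here $K$ and $T_0$ are large, and $\varepsilon,\Gamma_0,\rho,a$ are small.

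- Constants $c_0,C_0$ depend only on the vortex pair of Section 2.
- Constants $c,C$ and $O(\cdot)$ may depend on the parameters preceding $T_0$.
- Constants $C_*$ may also depend on $T_0$.

None of them depends on $a$ or $T$.

## 2. A smooth vortex pair

### 2.1 Level curves

Fix $w\in C^\infty(\mathbb R)$, positive on $(2,3)$ and zero elsewhere, with $\int Jw\,dJ=1$. Put $F(J)=\int_J^\infty w$.

Let $\mathcal H$ be the space of pairs $h=(h_+,h_-)$ of $H^3$ functions of $(\theta,J)\in\mathbb T\times[1,4]$ with zero $\theta$-mean for each $J$. Let $\Pi$ denote removal of the $\theta$-mean. For small $h$ define
$$Y[h_\pm]=\sqrt{2(J+h_\pm)}\,e^{i\theta},\qquad \chi_\pm=\pm i+\varepsilon Y[h_\pm].$$
The curve $\chi_\pm(\cdot,J)$ encloses area $2\pi\varepsilon^2J$. Let $\omega_\pm$ equal $\pm\varepsilon^{-2}F(J)$ on this curve, extended by constants inside and outside. Then $\int\omega_\pm=\pm2\pi$. Write $\omega[h]=\omega_++\omega_-$, let $c_\pm$ be the centroid of $\omega_\pm$, and set
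$$d=c_+-c_-=\frac1{2\pi}\int x\,\omega[h]\,dx.$$

Put $\mathcal D=\varepsilon^{-2}\partial_\theta$. In the coordinates $x=\pm i+\varepsilon\sqrt{2I}e^{i\theta}$, the field $\nabla^\perp\Psi$ reads $\dot\theta=\varepsilon^{-2}\Psi_I$, $\dot I=-\varepsilon^{-2}\Psi_\theta$. It therefore transports the curves exactly when
$$\partial_th+\mathcal D(\Psi\circ\chi)=0.\tag{2.1}$$

We use the notation
$$\langle f,g\rangle=\sum_\pm\pm\iint f_\pm g_\pm w\,d\theta\,dJ,\qquad \|f\|_w^2=\sum_\pm\iint |f_\pm|^2w\,d\theta\,dJ,$$
and $\ell_V(x)=V_2x_1-V_1x_2$, so that $\nabla^\perp\ell_V=V$.

A variation $\eta$ of $h$ produces the variation $\delta\omega$ given by $\int\phi\,\delta\omega=\langle\phi\circ\chi,\eta\rangle$. The centroids vary by
$$b_\pm\eta=\frac1{2\pi}\iint\chi_\pm\eta_\pm w,\qquad\text{and we put}\qquad \beta\eta=b_+\eta-b_-\eta=\frac1{2\pi}\langle\chi,\eta\rangle.$$
A centroid moves with the mean velocity of its vortex. By (2.1),
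$$b_\pm\mathcal D(\Psi\circ\chi)=\mp\frac1{2\pi}\int\nabla^\perp\Psi\,\omega_\pm,\qquad \beta\,\mathcal D\big((N\omega[h])\circ\chi\big)=0.\tag{2.2}$$
The second identity uses the antisymmetry of the Biot–Savart kernel.

**Lemma 3.** *Let $G$ be the integral operator whose kernel is $\frac1{2\pi}\log|x-x'|$ plus a smooth symmetric function. Let $\phi$ be smooth and $\Psi=G\omega[h]+\phi$. Then $h\mapsto\Pi(\Psi\circ\chi)$ is a smooth map from a neighbourhood of $0$ in $\mathcal H$ to $\mathcal H$. Its derivative is*
$$\mathcal L\eta=\Pi\big(A\eta+(G\delta\omega)\circ\chi\big),\qquad A=\Psi_I\circ\chi.$$
*This operator is symmetric for $\langle\cdot,\cdot\rangle$ and bounded for $\|\cdot\|_w$.*

*Proof.* Only the smoothness of the logarithmic self-interaction needs an argument. Rescale one core to unit size and let $\varpi(z)=F(|z|^2/2)$. Use a bounded linear extension operator to extend the map $Y[0]\mapsto Y[h_\pm]$ to a diffeomorphism $Z$, with $Z-\mathrm{id}$ small in $H^3$ and supported in $B_4$. The function $f=(N(\varpi\circ Z^{-1}))\circ Z$ solves
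$$f=N(\varpi\det DZ)-N\operatorname{div}\big((\mathsf a-\mathrm{Id})\nabla f\big),\qquad \mathsf a=\det DZ\,(DZ^{T}DZ)^{-1}.$$
Since $H^2$ is an algebra, a Neumann series solves this equation in $H^3(B_5)$, smoothly in $h$. ∎

### 2.2 The radial vortex

For the single vortex $\varpi$, the operator of Lemma 3 acts on the Fourier mode $n\ne0$ by
$$L_nf=\Omega f-\frac1{2|n|}\int\Big(\frac{\min(J,J')}{\max(J,J')}\Big)^{|n|/2}f(J')w(J')\,dJ',$$
where $\Omega(J)=\frac1{2J}\int\min(J,J')w(J')\,dJ'>0$. Call this operator $L$. Symmetrization gives
$$\int L_1f\,\bar f\,w=\frac14\iint\min(J,J')\Big|\frac{f(J)}{\sqrt J}-\frac{f(J')}{\sqrt{J'}}\Big|^2w(J)w(J')\,dJ\,dJ'.$$
On the support of $w$ we have $\min(J,J')\ge JJ'/3$. So this form is at least $\frac16\int|f|^2w$ when $\int\sqrt Jfw=0$. For $|n|\ge2$ the integral kernel is at most half of that for $n=1$. Hence $\int L_nf\,\bar fw\ge\frac12\int\Omega|f|^2w\ge\frac1{12}\int|f|^2w$. Also $L_1\sqrt J=0$. In summary,
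$$LY[0]=0,\qquad \iint (L\eta)\,\eta\, w\ge\frac1{12}\iint\eta^2w\quad\text{if }\iint Y[0]\,\eta\, w=0.\tag{2.3}$$

### 2.3 The pair

**Proposition 4.** *For small $\varepsilon>0$ there are a $C^\infty$ element $h_0\in\mathcal H$ and $W_0\in(0.45,0.55)$ with the following properties. Here $\Psi_0=N\omega[h_0]-\ell_{W_0}$, and $\mathcal L_0,A_0,\chi,b_\pm$ are evaluated at $h_0$.*

**(a)** *$\mathcal D(\Psi_0\circ\chi)=0$, $c_\pm=\pm i$, and $A_0$ vanishes nowhere. The function $\Psi_0$ is even in $x_1$ and odd in $x_2$.*

**(b)** *$\langle\mathcal L_0\eta,\eta\rangle\ge c_0\|\eta\|_w^2-C_0(|b_+\eta|^2+|b_-\eta|^2)$.*

**(c)** *For smooth $g\in\mathcal H$ with $\beta g=0$, and $p\in\mathbb C$, there are unique smooth $\eta\in\mathcal H$ and $V\in\mathbb C$ with*
$$\mathcal D(\mathcal L_0\eta-\ell_V\circ\chi)=g,\qquad b_\pm\eta=\pm p.$$

**(d)** *The smooth function $y=\Psi_0/x_2$ vanishes, with nonzero gradient, on an oval contained in $\{|x|>1.7\}$. The oval meets the real axis at two points $\pm x_*$, where $\partial_1y=\pm\lambda$ with $\lambda>0$. Its upper and lower arcs are orbits $\gamma_\pm(\tau)$ of $u_0=\nabla^\perp\Psi_0$, running from $x_*$ to $-x_*$. On the real axis, $y>0$ for $|x_1|>x_*$.*

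**(e)** *Let $(\eta_p,V_p)$ be the solution in (c) with $g=0$, and put $\psi_p=N\delta\omega-\ell_{V_p}$. Then*
$$\operatorname{Im}V_p=-W_0\operatorname{Re}p,\qquad\psi_p(\pm x_*)=0,\qquad\int_{\mathbb R}\psi_i(\gamma_+(\tau))\,d\tau<0.$$

*Proof.* We first give each core its own velocity $V_\pm$, and solve
$$\Pi\big((N\omega[h]-\ell_{V_\pm})\circ\chi_\pm\big)=0,\qquad (c_\pm\mp i)/\varepsilon=0\tag{2.4}$$
for $h$ and $v_\pm=\varepsilon V_\pm$. In the rescaled variables this system is smooth through $\varepsilon=0$. There it decouples, and $(h,v)=0$ is a solution. Up to signs and constant factors, the derivative for each core is
$$(\eta,v)\mapsto\Big(L\eta-\ell_v(Y[0]),\ \iint Y[0]\,\eta\,w\Big).$$
This map is Fredholm of index zero, since $L-\Omega$ is compact. If $(\eta,v)$ lies in its kernel, pairing with $\ell_v(Y[0])$ gives $v=0$. Then (2.3) gives $w\eta=0$, so $\Omega\eta=0$. The derivative is thus invertible. The implicit function theorem gives a locally unique solution with $h_0=O(\varepsilon)$, at which the derivative is uniformly invertible.

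*(a)* By (2.2), $V_+=V_-$, and this common value is the mean of $\nabla^\perp N\omega_-$ with respect to $\omega_+$. It tends to $1/2$. Uniqueness gives the two reflection symmetries, so the value is a real number $W_0$. Also $A_0\to\pm\Omega$ uniformly.

Suppose $h_0\in C^j$. Then $\Psi_0\in C^{j+1}$, and the curves are regular level sets $I=I(\theta,\psi)$ of class $C^{j+1}$. Their label $J$ is the $\theta$-mean of $I(\theta,\psi)$, which has nonzero derivative in $\psi$. So $h_0\in C^{j+1}$, and by induction $h_0$ is smooth.

*(b)* As $\varepsilon\to0$ we have $h_0\to0$ in $C^1$. Hence $\mathcal L_0\to(L,-L)$ in the operator norm of $\|\cdot\|_w$, and $2\pi b_\pm/\varepsilon$ tends to the constraint in (2.3). This gives coercivity on $\ker b_+\cap\ker b_-$, and (b) follows.

*(c)* Invertibility of the derivative of (2.4) gives a unique solution with separate multipliers $V_\pm$. Differentiating the second identity in (2.2) at the steady pair gives $V_+-V_-=\beta g=0$. For regularity, note that $A_0\eta=f+\nu(J)$, where $f$ is smoother than $\eta$. The condition that $\eta$ has zero mean expresses $\nu$ through $f$ and $A_0$. So $\eta$ is smooth by induction.

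*(d)* Away from $\pm i$, $\Psi_0$ converges smoothly to the stream function of the point-vortex pair,
$$\Psi^{pv}=\log\frac{|x-i|}{|x+i|}+\frac{x_2}2 .$$
The zero set of $\Psi^{pv}/x_2$ is the classical oval $|x|^2=2x_2\coth(x_2/2)-1$. It is a regular level set, and $|x|\ge\sqrt3$ on it. Moreover $y(x_1,0)\to\frac12-\frac2{1+x_1^2}$ in $C^1(\mathbb R)$. The claims follow, with $x_*\to\sqrt3$ and $\lambda\to\sqrt3/4$.

*(e)* The solution is real-linear in $p$. For $p=1$ it is an infinitesimal clockwise rotation of the pair. Thus $V_1=-iW_0$ and $\psi_1=x^\perp\cdot\nabla\Psi_0$, which vanishes at $\pm x_*$. For $p=i$, symmetry shows that $V_i$ is real and $\psi_i$ is odd in $x_2$.

Uniform invertibility gives $\|\eta_i\|_{H^3}=O(1/\varepsilon)$. By Taylor's formula,
$$\int\phi\,\delta\omega_\pm=2\pi\,\partial_2\phi(\pm i)+O(\varepsilon).$$
Also, $V_i$ is the variation of the mean velocity in (a). So $\psi_i$ converges smoothly, away from $\pm i$, to the derivative at $q=1$ of the stream function of the point-vortex pair at $\pm iq$. That stream function is $\Psi^{pv}(x/q)$, and the derivative is $-x\cdot\nabla\Psi^{pv}$.

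On $\gamma_+$ we have $d\tau=|dx|/(x_2|\nabla y|)$, and $\psi_i/x_2$ converges uniformly. The integral therefore tends to $-\int x\cdot n\,|dx|$ over the upper arc, with $n$ the outer normal. This is minus the area enclosed by the oval. ∎

We now fix $\varepsilon$, small enough that all the curves lie within $1/8$ of $\pm i$.

## 3. An approximate solution with $m$ pairs

Consider $m$ copies of a pair, rotated by the powers of $\zeta=e^{2\pi i/m}$, together with a point vortex of circulation $2\pi\Gamma$ at the origin, where $0\le\Gamma\le\Gamma_0$. The point vortex will later be replaced by the tracer.

Write the physical position as $X=e^{i\alpha(t)}(r(t)+x)$, and put
$$\mu=1/r,\qquad W=\dot r,\qquad B=r\dot\alpha,\qquad V=W+iB.$$
Let $\omega(x)$ be the vorticity of one pair, so $\int\omega=0$. Up to a constant, the stream function in the moving frame is, for $|x|\le R$,
$$\Psi[\omega]=N\omega+N_\mu\omega+\Gamma\log|1+\mu x|-\ell_V-\tfrac12\mu B|x|^2,\tag{3.1}$$
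where
$$N_\mu\omega(x)=\frac1{2\pi}\sum_{j=1}^{m-1}\int\log\Big|1+\mu\frac{x-\zeta^jx'}{1-\zeta^j}\Big|\,\omega(x')\,dx'.$$
The kernel of $N_\mu$ is symmetric, and smooth through $\mu=0$.

Put $\kappa=(m^2-1)/24$. The identity $\sum_j|1-\zeta^j|^{-2}=2\kappa$ gives $\sum_j\zeta^j(1-\zeta^j)^{-2}=-2\kappa$ and $\sum_j\zeta^j(1-\zeta^j)^{-3}=-\kappa$. Hence
$$N_\mu\omega=\text{const}-2\kappa\mu^2\operatorname{Re}(d\,x)+\mu^3\big(\kappa\operatorname{Re}(d\,x^2)+\text{affine}\big)+O(\mu^4).\tag{3.2}$$

If $h$ and $V$ are functions of $\mu$, the residual in (2.1) is
$$\mathcal R=-W\mu^2\partial_\mu h+\mathcal D\big(\Psi[\omega[h]]\circ\chi\big).$$

**Proposition 5.** *For $\Gamma_0$ small there are polynomials in $\mu$,*
$$\hat h=h_0+O(\mu^2),\qquad V=W_0+i\Gamma\mu+O(\mu^2),$$
*whose coefficients are smooth and depend continuously on $\Gamma$, such that $\mathcal R=O(\mu^K)$ in every $C^j$ norm.*

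*Put $\hat\omega=\omega[\hat h]$, and let $\hat\Psi$ be $\Psi[\hat\omega]$ normalized to vanish at $x_*$. Then*
$$\hat\Psi=\Psi_0+\mu^2\Psi_2+\mu^3\Psi_3+O(\mu^4),\qquad\Psi_2(\pm x_*)=0.$$
*There is $M>0$, independent of $\Gamma$, such that*
$$\pm\Big(-2W_0\int_{\mathbb R}\Psi_2(\gamma_\pm(\tau))\,d\tau-\Psi_3(-x_*)\Big)\ge M.\tag{3.3}$$

Inequality (3.3) says that fluid crosses both arcs of the oval outward.

*Proof.* Start with $h=h_0$ and $V=W_0+i\Gamma\mu-4\kappa\mu^2$. By (3.1) and (3.2), up to a constant,
$$\Psi=\Psi_0-\Gamma\mu^2x_1^2+O(\mu^3).$$
By (2.2), $g=\mathcal D(x_1^2\circ\chi)$ satisfies $\beta g=0$. Add to $(h,V)$ the corresponding solution of Proposition 4(c) with $p=0$, multiplied by $\Gamma\mu^2$. Now $\mathcal R=O(\mu^3)$. The $\mu^2$ coefficient of $\Psi$ is $\Gamma\psi^\sharp$ for a fixed function $\psi^\sharp$, which is even in $x_1$ by uniqueness.

For the induction we use the following consequence of (2.2) and (3.2), with $\beta$ evaluated at $h$:
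$$\beta\mathcal R=-W\mu^2\partial_\mu d+i\mu Bd+i\Gamma\mu^2\bar d-\mu^3S(\mu,h,\Gamma).\tag{3.4}$$
Here $S$ is smooth and $S(0,h,0)=2i\kappa\bar d^{\,2}$. Note that $d=2i+O(\mu^2)$.

Suppose $\mathcal R=O(\mu^n)$ with $n\ge3$. Adding $\mu^{n-1}(\eta_p,V_p)$ to $(h,V)$ preserves this bound. By Proposition 4(e), it changes the $\mu^n$ coefficient of (3.4) by
$$-2(n-1)W_0\,p+2W_0\operatorname{Re}p.$$
This real-linear map of $p$ is invertible. Choose $p$ so that the coefficient vanishes. Then the $\mu^n$ coefficient of $\mathcal R$ satisfies the condition in Proposition 4(c). A further correction of order $\mu^n$, given by (c) with $p=0$, yields $\mathcal R=O(\mu^{n+1})$. After finitely many steps, $\mathcal R=O(\mu^K)$.

Up to a constant, $\Psi_2=\Gamma\psi^\sharp+\psi_p$, where $p$ comes from the step $n=3$. Hence $\Psi_2(-x_*)=\Psi_2(x_*)=0$.

Now let $\Gamma=0$. Every step then preserves oddness in $x_2$, so $\Psi_3(-x_*)=0$. The equation for $p$ at $n=3$ is $8i\kappa-4W_0p+2W_0\operatorname{Re}p=0$. Thus $\Psi_2=(2\kappa/W_0)\psi_i$. For both signs, the left side of (3.3) equals $-4\kappa\int\psi_i(\gamma_+)\,d\tau$, which is positive by Proposition 4(e). Continuity in $\Gamma$ finishes the proof. ∎

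Define the frame by
$$\dot r=W(1/r),\qquad \dot\alpha=B(1/r)/r,\qquad r(T_0)=W_0T_0,\qquad\alpha(T_0)=0.$$
For $t\ge T_0$ we have $2/5\le\dot r\le3/5$ and $2t/5\le r\le3t/5$. Hatted quantities are now regarded as functions of $t$.

## 4. The cores, solved backward in time

Let $U=B(i,\frac12)\cup B(-i,\frac12)$. Let $\mathcal E_T$ be the set of continuous functions $e$ on $[T_0,T]\times\overline U$ that are harmonic in $x$ and satisfy $|e|\le t^{-K}$.

**Proposition 6.** *Let $K$ be large, depending only on $s$ and the pair. For every $T>T_0$ and $e\in\mathcal E_T$, the problem*
$$\partial_t\omega+\nabla^\perp(\Psi[\omega]+e)\cdot\nabla\omega=0,\qquad\omega(T)=\hat\omega(T),$$
*has a solution on $[T_0,T]$, supported within $1/4$ of $\pm i$, with*
$$\|\omega(t)-\hat\omega(t)\|_{C^s}\le t^{-5}.$$

Since $m=2K$, it matters in the proof that all the powers of $t$ we lose are independent of $m$.

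*Proof.* Cut off $\Psi[\omega]-N\omega+e$ inside $U$, leaving it unchanged within $1/3$ of $\pm i$. The modified problem has a solution that is smooth in $x$. The estimates below show that its support never reaches the cutoff. Let $u$ be its velocity, and $\hat u=\nabla^\perp\hat\Psi$.

**Step 1: labels and bootstrap.** Let $\Theta$ be smooth and nondecreasing, with $\Theta(J)=J$ on $[\frac74,\frac{13}4]$ and $\Theta'=0$ outside $[\frac32,\frac72]$. Let $\hat\vartheta_\pm$ equal $\Theta(J)$ on the curve $\hat\chi_\pm(\cdot,J)$, extended by constants. Let $\vartheta_\pm$ be transported by $u$, with the same values at time $T$. Then $\omega=\sum\pm\varepsilon^{-2}F(\vartheta_\pm)$, and likewise with hats.

The difference $\xi=\vartheta-\hat\vartheta$ solves
$$(\partial_t+u\cdot\nabla)\xi=-(u-\hat u)\cdot\nabla\hat\vartheta+O(t^{-K}),\qquad\xi(T)=0.\tag{4.1}$$
The error bound holds in every $C^j$ norm, and the right side is supported in $\{\frac32\le J\le\frac72\}$. On the annuli,
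$$u-\hat u=\nabla^\perp\big((N+N_\mu)(\omega-\hat\omega)+e\big).$$

Assume on $[t_1,T]$ that $\xi$ is supported within $1/4$ of $\pm i$, and that
$$\|\xi\|_{C^s}\le1,\qquad\|\xi\|_{L^2}\le t^{4-K}.\tag{4.2}$$
For $s\ge15$ and $K\ge12$, interpolation gives
$$\|\xi\|_{C^3}\le C\|\xi\|_{L^2}^{3/4}\le Ct^{-K/2}.\tag{4.3}$$

**Step 2: the flow grows polynomially.** In the coordinates $(\theta,J)$ given by $\hat\chi$, particles satisfy
$$\dot\theta=\varepsilon^{-2}A_0(\theta,J)+O(t^{-2}),\qquad\dot J=O(t^{-3}),$$
with errors measured in $C^1$. So every trajectory that meets $\{\frac32\le J\le\frac72\}$ stays in $\{\frac54<J<\frac{15}4\}$. These trajectories carry the support of $\xi$, which improves the support assumption.

Since $A_0\ne0$, a fixed change of angle $\theta\mapsto\phi(\theta,J)$ gives $\dot\phi=\Omega_0(J)+O(t^{-2})$. For a tangent vector, the quantity $|\delta J|+|\delta\phi|/t$ then has logarithmic derivative at most $C_0/t+C/t^2$. Hence the flow from time $t$ to time $t'\ge t$ satisfies $|D\Phi_{t,t'}|\le C(t')^{C_0}$ on these trajectories.

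The velocity is bounded in $C^s$. Duhamel's formula for the higher variational equations therefore gives polynomial bounds for $D^j\Phi_{t,t'}$, $j\le s$, with exponents depending only on $s$ and the pair. Integrating (4.1) along the flow and using Schauder estimates, we obtain
$$\|\xi(t)\|_{C^s}\le C\int_t^T(t')^{n_s}\big(\|\xi(t')\|_{C^{s-1/2}}+(t')^{-K}\big)\,dt',\tag{4.4}$$
where $n_s$ depends only on $s$ and the pair.

**Step 3: the linearized equation.** By (4.3), the level sets $\{\vartheta_\pm=J\}$ for $2\le J\le3$ are graphs $h=\hat h+\eta$. They satisfy $\|\eta\|_{C^3}\le Ct^{-K/2}$, and $|\xi|\le C|\eta|$ at corresponding points. Area preservation shows that $\eta$ has zero $\theta$-mean. Since $|F(\vartheta)-F(\hat\vartheta)|\le w(\vartheta)|\xi|+C\xi^2$, we have
$$\|\omega-\hat\omega\|_{L^2}\le C\|\eta\|_w+Ct^{-K}.\tag{4.5}$$

Extend $\eta$ boundedly to an element of $\mathcal H$. The extension does not affect anything on $2\le J\le3$. There, (2.1), Lemma 3 and Taylor's formula give
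$$\partial_t\eta+\mathcal D\mathcal L\eta=g,\qquad\|g\|_w\le Ct^{-K},\qquad\eta(T)=0.\tag{4.6}$$
From now on $\mathcal L$, $b_\pm$ and $\beta$ are evaluated at $\hat h(t)$. They differ from those of the pair by $O(t^{-2})$, and their time derivatives are $O(t^{-3})$, in the operator norms of $\|\cdot\|_w$. In particular, Proposition 4(b) holds for them.

**Step 4: translations.** For $v\in\mathbb C$ let $\tau_v=-\mathcal D(\ell_v\circ\hat\chi)$. This variation translates the pair, so $\delta\omega=-v\cdot\nabla\hat\omega$ and $b_\pm\tau_v=v$. Let $v^\theta$ be the $\theta$-component of $v$ in the coordinates $(\theta,I)$. The chain rule gives
$$\mathcal L\tau_v=\Pi\Big[\big(v\cdot\nabla\hat\Psi-(N+N_\mu)(v\cdot\nabla\hat\omega)\big)\circ\hat\chi-v^\theta\,\partial_\theta(\hat\Psi\circ\hat\chi)\Big].$$
We check the terms in turn.

- The terms containing $N$ cancel.
- The terms containing $N_\mu$ are constants plus $O(\mu^3)$. This follows from (3.2), since $v\cdot\nabla\hat\omega$ has zero mass and zero first moment.
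- The remaining terms of (3.1) contribute constants plus $O(\Gamma\mu^2+\mu^3)$.
- $\partial_\theta(\hat\Psi\circ\hat\chi)=O(\mu^3)$, by the definition of $\mathcal R$.

All of these are smooth in $\mu$. For $\Gamma_0$ small and $T_0$ large, we conclude that
$$\|\mathcal L\tau_v\|_w\le t^{-2}|v|,\qquad\|\partial_t(\mathcal L\tau_v)\|_w\le t^{-3}|v|.\tag{4.7}$$
By symmetry, $\langle\dot{\mathcal L}\tau_v,\tau_v\rangle=\langle\partial_t(\mathcal L\tau_v),\tau_v\rangle-\langle\partial_t\tau_v,\mathcal L\tau_v\rangle$ for fixed $v$. Therefore
$$|\langle\dot{\mathcal L}\tau_v,\tau_v\rangle|\le C_0t^{-3}|v|^2.\tag{4.8}$$

**Step 5: energy.** Put
$$v=b_+\eta,\qquad p=\beta\eta,\qquad\eta'=\eta-\tau_v,\qquad \mathcal N^2=\|\eta'\|_w^2+t^{-2}|v|^2.$$
Then $b_+\eta'=0$, $b_-\eta'=-p$, and $\|\eta\|_w\le C_0t\mathcal N$. By Proposition 4(b) and (4.7), there is $\Lambda$, depending only on the pair, such that
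$$\mathcal Q=\langle\mathcal L\eta,\eta\rangle+\Lambda\big(|p|^2+t^{-2}|v|^2\big)\quad\text{satisfies}\quad c_0\mathcal N^2\le\mathcal Q\le C_0\mathcal N^2 .$$

We differentiate each part of $\mathcal Q$. Since $\langle\mathcal L\eta,\mathcal D\mathcal L\eta\rangle=0$,
$$\frac d{dt}\langle\mathcal L\eta,\eta\rangle=\langle\dot{\mathcal L}\eta,\eta\rangle+2\langle\mathcal L\eta,g\rangle.$$
Here $\|\mathcal L\eta\|_w\le C_0\mathcal N$ by (4.7), and $|\langle\dot{\mathcal L}\eta,\eta\rangle|\le(C_0t^{-1}+Ct^{-2})\mathcal N^2$ by (4.8).

Integration by parts in $\theta$ gives $|b_+\mathcal D\mathcal L\eta|\le C_0\|\mathcal L\eta\|_w$. Hence $|\dot v|\le C_0(\mathcal N+\|g\|_w)$.

Similarly, $\beta\mathcal D\mathcal L\eta=-\frac1{2\pi}\langle\mathcal L\mathcal D\hat\chi,\eta\rangle$. The real and imaginary parts of $\mathcal D\hat\chi$ are unit translations, so (4.7) gives $|\dot p|\le C_0(\mathcal N/t+\|g\|_w)$.

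Together these estimates yield
$$|\dot{\mathcal Q}|\le C_0t^{-1}\mathcal Q+Ct^{-K}\sqrt{\mathcal Q},\qquad\mathcal Q(T)=0.$$
For $K>C_0+1$, backward integration gives $\mathcal N\le Ct^{1-K}$. Hence $\|\eta\|_w\le Ct^{2-K}$.

**Step 6: closing the bootstrap.** By (4.1) and (4.5), $\|\xi\|_{L^2}\le Ct^{3-K}$. By (4.2) and interpolation, $\|\xi\|_{C^{s-1/2}}\le Ct^{-(K-4)/(2s+2)}$. Choose $K$ so that $(K-4)/(2s+2)\ge n_s+7$. Then (4.4) gives $\|\xi\|_{C^s}\le Ct^{-6}$.

For large $T_0$, both bounds strictly improve (4.2). So they hold on all of $[T_0,T]$, and $\|\omega-\hat\omega\|_{C^s}\le C\|\xi\|_{C^s}\le t^{-5}$. ∎

## 5. The tracer, solved forward in time

In this section $\omega\in C([T_0,T];C^2)$ is any function supported in $U$ with
$$\int\omega=0,\qquad\|\omega\|_{L^1}=4\pi,\qquad\|\omega-\hat\omega\|_{C^1}\le t^{-5}.\tag{5.1}$$
Let $u_c$ be the velocity induced in the physical plane by its $m$ rotated copies. In the moving frame, define the front and rear squares
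$$Q=\{|x_1-x_*|\le\rho,\ |x_2|\le\rho\},\qquad Q'=-Q.$$

Fix $f\in C_c^\infty(B_1)$ with $0\le f\le1$ and $f=1$ on $B_{1/2}$. Put $\delta=2C_1T_0^{-2}$, where $C_1$ is fixed in Step 1 below. Let $\sigma(T_0)$ be the sum of the $m$ rotated copies of $a\,f((x-x_*)/\delta)$, and **define $\Gamma$ by $2\pi\Gamma=\int\sigma(T_0)$**. Then $\Gamma\le\Gamma_0$ for small $a$. There is no circularity, because all the constants are uniform in $\Gamma\le\Gamma_0$.

In the physical plane, solve
$$\partial_t\sigma+(u_c+\nabla^\perp N\sigma)\cdot\nabla\sigma=0.$$
The solution is $m$-fold symmetric, and $0\le\sigma\le a$. Put
$$E=N\sigma-\Gamma\log|X|,\qquad\delta_t=16\,\delta\, e^{-\lambda(t-T_0)/2}.$$
A *particle* is a trajectory starting in the disc $|x-x_*|\le\delta$. Let $S_t$ be the set of positions of the particles that lie in $Q$ at time $t$.

**Proposition 7.** *The following hold on $[T_0,T]$.*

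**(i)** *A particle stays in $Q\cap\{|x_1-x_*|\le\rho/2\}$ until the time $\tau$, if any, at which it crosses a horizontal side of $Q$ transversally. It never returns to $Q$. It never meets $\overline U$, or the other rotated copies of $Q\cup\overline U$. It always satisfies $|X|\le2t$, and it satisfies $|X|\le r(t)-t/20$ for $t\ge2\tau$.*

**(ii)** *Every horizontal section of $S_t$ has diameter at most $\delta_t/2$.*

**(iii)** *$|\nabla E|\le\frac12t^{-K}$ for $|x|\le R$.*

*Proof.* We argue by continuity. Assume on $[T_0,t_1)$ that
$$|\nabla E|\le t^{-4}\ \text{ for }|x|\le R,\qquad\text{horizontal sections of $S_t$ have diameter at most }\delta_t.\tag{5.2}$$
We prove (i)–(iii) up to and including time $t_1$. This suffices: both bounds in (5.2) hold strictly at $T_0$ when $a$ is small, and the largest diameter of a section is upper semicontinuous in $t$ by compactness.

By (5.1) and (5.2), particles in $|x|\le R$ satisfy
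$$\dot x=\nabla^\perp\hat\Psi(t,x)+O(t^{-4})=u_0(x)+O(t^{-2}).\tag{5.3}$$

**Step 1: ejection.** In this step, $o(1)$ refers to $T_0\to\infty$, uniformly over particles. The functions $(y,x_2)$ are coordinates on $Q$ and on $Q'$. Since $\Psi_0=x_2y$,
$$\dot y=-y\,\partial_1y+O(t^{-2}),\qquad\dot x_2=x_2\,\partial_1y+O(t^{-2}).\tag{5.4}$$
For small $\rho$, we have $\partial_1y\ge\lambda/2$ on $Q$ and $\partial_1y\le-\lambda/2$ on $Q'$.

*The front.* While the particle is in $Q$, (5.4) gives $|y|\le Ct^{-2}$. Since $y$ is even in $x_2$, this implies $|x_1-x_*|\le C_0\rho^2+Ct^{-2}\le\rho/2$. Fix $C_1$ so large that, in $Q$,
$$\frac d{dt}|x_2|\ge\frac\lambda4|x_2|\qquad\text{whenever }|x_2|\ge C_1t^{-2}.\tag{5.5}$$
Let $t_*$ be the first time at which $|x_2|\ge C_1t^{-2}$. If there is no such time, the particle stays in $Q$. Otherwise suppose $x_2(t_*)>0$. The other case is the same, using the lower sign in (3.3).

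At time $t_*$ we have $|x-x_*|\le Ct_*^{-2}$, so $\hat\Psi(t_*,x(t_*))=O(t_*^{-4})$. By (5.5), the particle leaves $Q$ through the top within time $C\log t_*$. By (5.3), it then follows $\gamma_+$ for a bounded time and enters $Q'$ through the top, with $|y|\le Ct^{-2}$.

*The rear.* Consider times $t\le t_*+\sqrt{t_*}$ during this visit to $Q'$. By (5.4), for almost every such time,
$$\frac d{dt}(|y|-|x_2|)\ge\frac\lambda2(|y|+|x_2|)-Ct^{-2}.\tag{5.6}$$
Integrate (5.5) and (5.6). The time integrals of $|x-x_*|$ in $Q$ after $t_*$, and of $|x+x_*|$ in $Q'$, are then at most $C_0\rho+o(1)$. The same bound holds for $\gamma_+$. Since $\Psi_2(\pm x_*)=0$,
$$\int_{t_*}^t\Psi_2(x(t'))\,dt'=\int_{\mathbb R}\Psi_2(\gamma_+)\,d\tau+O(\rho)+o(1),$$
where the constant in $O(\rho)$ is independent of $\rho$.

By (5.3) and Proposition 5,
$$\frac d{dt}\hat\Psi(t,x(t))=-2W_0\mu^3\Psi_2(x(t))+O(t^{-4}),\qquad\hat\Psi(t,-x_*)=\mu^3\Psi_3(-x_*)+O(t^{-4}).$$
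On our time interval, $\mu(t)/\mu(t_*)=1+o(1)$. For $\rho$ small and $T_0$ large, (3.3) therefore gives
$$H:=\hat\Psi(t,x(t))-\hat\Psi(t,-x_*)\ge\tfrac12M\mu^3.$$
On the other hand, $|H-x_2y|\le Ct^{-2}(|y|+|x_2|)$. These two inequalities have two consequences.

First, $|y|+|x_2|\ge ct^{-3/2}$. By (5.6), the bounded quantity $Z=|y|-|x_2|$ satisfies $\dot Z\ge c\max(|Z|,t^{-3/2})$. The visit thus lasts at most $C\log t_*$, and it ends before $t_*+\sqrt{t_*}$.

Second, $y+x_2$ cannot vanish, because $y=-x_2$ would give $H\le Ct^{-4}$. It is positive at entry, so it stays positive.

The velocity points inward on the horizontal sides of $Q'$. So the particle leaves through a vertical side, where $|y|\ge c$. Since $|y|\le Ct^{-2}$ at entry, the visit lasts at least $c\log t_*$, and (5.4) gives $x_2=o(1)$ at exit. Hence $y>0$ at exit. The particle leaves through the left side, outside the oval.

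*Escape.* On the real axis $u_0=(-y,0)$. By Proposition 4(d), the particle reaches $x_1=-R+2$ with $x_2=o(1)$ after a further bounded time. So by time $\tau+C\log\tau$ it has entered the region $|X|\le r-R+3$.

Every point of that region is at distance at least $20m$ from all the cores, so $|u_c|\le1/10$ there. Also $|\nabla N\sigma|\le Ca\le1/10$. Since $\dot r\ge2/5$, the gap $r-|X|$ increases from then on at rate at least $1/5$. This proves (i).

**Step 2: thinness.** Split the velocity induced by $\sigma$ as $v^{\rm in}+v^{\rm out}$, induced by $\sigma1_Q$ and $\sigma1_{Q^c}$ respectively. By (i), $\sigma1_Q$ is supported in $S_t$. By (5.2), $|S_t\cap B(x,D)|\le2D\delta_t$ for all $x$ and $D$. We claim that
$$|v^{\rm in}(x)-v^{\rm in}(x')|\le C_0a\,(|x-x'|+\delta_t).\tag{5.7}$$
To see this, put $D=|x-x'|+\delta_t$. The vorticity in $B(x,2D)$ contributes at most $C_0aD$ to each velocity. By a dyadic decomposition, the rest contributes to the difference at most
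$$C_0aD\int_{S_t\setminus B(x,2D)}\frac{dz}{|x-z|^2}\le C_0a\,\delta_t .$$
This proves (5.7).

For the outer part, $|\nabla v^{\rm out}(z)|\le C_0a\,|\log\operatorname{dist}(z,\partial Q)|$ in the interior of $Q$. The distance to $\partial Q$ is concave on $Q$, and it is at least $\frac12(\rho-|x_2|)$ at a particle. By (5.5), a particle with $|x_2|\ge\rho/2$ approaches the boundary at speed at least $\lambda\rho/8$. So along any particle in $Q$,
$$\int_{t'}^t|\log\operatorname{dist}(x,\partial Q)|\le C(1+t-t').$$
The rest of the velocity in $Q$ has gradient $\operatorname{diag}(-\lambda,\lambda)$, up to an error $C_0\rho+Ct^{-2}$.

Let $\Delta$ be the difference of two particles in $Q$. The estimates above show that, as long as $|\Delta|\ge\delta_t/8$,
$$|\dot\Delta-(-\lambda\Delta_1,\lambda\Delta_2)|\le q(t)|\Delta|,\qquad\int_{t'}^tq\le\nu\,(1+t-t').$$
Here $\nu$ is as small as we wish, by the choice of $\rho$, then $T_0$, then $a$.

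By Gronwall's inequality, over a backward time step of length at most one, $\Delta$ differs from the linear evolution by at most $C_0\nu$ times its initial length. For small $\nu$, each backward unit step therefore preserves the cone $|\Delta_2|\le|\Delta_1|$ and multiplies $|\Delta_1|$ by at least $e^{\lambda/2}$.

Suppose now that $\Delta_2(t)=0$ and $|\Delta_1(t)|>\delta_t/2$. Both particles were in $Q$ at all earlier times. Going backward, we get
$$|\Delta(t')|\ge\tfrac12e^{\lambda(t-t')/2}|\Delta(t)|>\delta_{t'}/4.$$
So the condition $|\Delta|\ge\delta_{t'}/8$ persists down to $T_0$, where $|\Delta|>4\delta$. This is impossible, because the initial disc has diameter $2\delta$. This proves (ii).

**Step 3: the far field.** At time $t$, call a particle, or a rotated copy of one, *old* if $\tau\le t/2$, and *young* otherwise. By (ii) and area preservation, the young particles fill an area of at most $C_*e^{-\lambda t/4}$. By (i), at old particles we have $|u_c|\le C/t$, and hence $|X|\,|u_c|\le C$.

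Let $M_n=\int|X|^n\sigma\,dX$ for even $n\le m$. In $\dot M_n$ we symmetrize the self-interaction, using $\sigma\ge0$ and
$$\big|\nabla|X|^n-\nabla|X'|^n\big|\le C|X-X'|\big(|X|^{n-2}+|X'|^{n-2}\big).$$
This gives
$$\dot M_n\le CM_{n-2}+n\int|X|^{n-1}|u_c|\,\sigma\le CM_{n-2}+C_*a\,t^{n-1}e^{-\lambda t/4}.$$
By induction, $M_n\le C_*a\,t^{n/2}$.

By symmetry, $\int X^j\sigma\,dX=0$ for $0<j<m$. Insert the identity
$$\frac1{X-X'}=\sum_{j=0}^{m-1}\frac{X'^j}{X^{j+1}}+\frac{(X'/X)^m}{X-X'}$$
into the complex form of the Biot–Savart law. The term $j=0$ is the field of $\Gamma\log|X|$, so
$$|\nabla E(X)|\le\frac1{2\pi}\int\frac{|X'/X|^m}{|X-X'|}\,\sigma(X')\,dX'.$$
Let $|x|\le R$, so that $|X|\ge t/5$. Old particles are at distance at least $1$ from $X$, and they contribute at most $Ct^{-m}M_m$. Young particles contribute at most $Ca$ times the square root of their area. Since $m=2K$, we obtain $|\nabla E|\le C_*a\,t^{-K}$. Choosing $a$ small proves (iii). ∎

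## 6. Proof of Theorem 1

**An exact solution.** Fix $T$. Given $e\in\mathcal E_T$, Proposition 6 produces cores $\omega$ satisfying (5.1). Proposition 7 then produces a tracer. In the moving frame, put
$$\tilde e(t,x)=E(t,x)-E(t,0),\qquad x\in\overline U.$$
By Proposition 7(i) and (iii), $\tilde e\in\mathcal E_T$.

The set $\mathcal E_T$ is closed and convex in the uniform norm. The map $e\mapsto\tilde e$ is continuous, by continuous dependence for the two evolution problems. Its image is uniformly Lipschitz in $(t,x)$, because $\partial_tN\sigma=-N\operatorname{div}\big((u_c+\nabla^\perp N\sigma)\sigma\big)$ is bounded. Schauder's theorem gives a fixed point.

At a fixed point, the cores and the tracer are transported by the same velocity, namely the one induced by their sum. So the $m$ copies of $\omega$ together with $\sigma$ solve (1.1) on $[T_0,T]$.

Now let $T\to\infty$. The frame and $\sigma(T_0)$ do not depend on $T$. The cores are uniformly bounded in $C^s$ and uniformly Lipschitz in time. Along a subsequence they converge in $C^{s-1}$, locally uniformly in time, and the tracers converge by continuous dependence. We obtain a solution $\omega^{\rm tot}$ of (1.1) on $[T_0,\infty)$, with datum in $C^{s-1}_c\subset C^k_c$. Its cores satisfy (5.1) for all $t$, so Proposition 7 holds for all $t$.

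**Exponential growth.** Consider the initial segment from $x_*-i\delta/2$ to $x_*+i\delta/2$, on which $\sigma=a$. By (5.5), its endpoints leave $Q$ in finite time, through the bottom and the top respectively. Let $t$ be larger than twice these exit times.

To each point of the segment, assign its height $x_2$ at time $\min(t,\tau)$. This function is continuous, because exits are transversal, and it runs from $-\rho$ to $\rho$. So every horizontal line with $|x_2|<\rho$ contains a point of $Q$ where $\omega^{\rm tot}(t)=a$. By Proposition 7(i) and (ii), the same line contains a point within distance $\delta_t$ where $\omega^{\rm tot}(t)=0$.

Apply Hölder's inequality on each line and integrate in $x_2$. This gives
$$\|\nabla\omega^{\rm tot}(t)\|_{L^p}\ge a\,(2\rho)^{1/p}\,\delta_t^{-(1-1/p)},\qquad\|\omega^{\rm tot}(t)\|_{C^\alpha}\ge a\,\delta_t^{-\alpha}.$$

**Linear bounds.** The image of the segment is a curve on which $\omega^{\rm tot}=a$. It contains a point of $Q$, where $|X|\ge r$, and an old particle, where $|X|\le r-t/20$. Its diameter is therefore at least $t/20$.

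Every line perpendicular to the chord between these two points, and crossing that chord, meets the curve. Hence $\|\nabla\omega^{\rm tot}\|_{L^1}\ge at/20$. The support has constant area, so Hölder's inequality gives a linear lower bound in every $L^p$, uniformly in $p$.

Finally, $\|\omega^{\rm tot}\|_\infty=\varepsilon^{-2}F(0)$ does not depend on $k$. Shift $T_0$ to $0$, and normalize the amplitude by the symmetry $\omega\mapsto b\,\omega(bt,x)$. Theorem 1 follows, with $c=\lambda\varepsilon^2/(2F(0))$. ∎

## 7. Proof of Corollary 2

We use a standard stability fact. If a sequence of data is bounded in $L^1\cap C^2_b$ and converges locally uniformly, then the solutions converge in $C^1_{\rm loc}$, uniformly on bounded time intervals. It follows from the a priori $C^2$ bound, the Arzelà–Ascoli theorem and uniqueness, because vorticity at distance $D$ induces a velocity $O(1/D)$.

For $n\ge1$, take the datum of Theorem 1 with $k=n+2$. Multiply it by a small constant to obtain $f_n$ with
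$$\|f_n\|_{L^1}+\|f_n\|_{H^n}+\|f_n\|_{C^2}\le2^{-n}.$$
The gradient of its solution still grows exponentially. So there are $t_n\uparrow\infty$ such that this gradient has sup norm at least $4e^{\gamma(t)}$ for all $t\ge t_n$.

Mollify $f_n$ to obtain $g_n\in C_c^\infty$ with the same norm bound. If the mollification is fine enough, then for $t\in[t_n,t_{n+1}]$ the gradient of the solution from $g_n$ is at least $3e^{\gamma(t)}$ at some point of a fixed ball $B_n$.

Choose points $x_n$ inductively, and let $\omega^n$ be the solution with datum $\sum_{j\le n}g_j(\cdot-x_j)$. By the stability fact, we can take $|x_n|$ so large that, for $t\le t_{n+1}$:

- $\omega^n$ is within $2^{-n}$ of $\omega^{n-1}$ in $C^1$ on $\bigcup_{j<n}(x_j+B_j)$;
- $\omega^n$ is within $2^{-n}$ of the translated solution from $g_n$ in $C^1$ on $x_n+B_n$.

The datum $\omega_0=\sum_jg_j(\cdot-x_j)$ lies in $L^1\cap\bigcap_nH^n$, and its solution $\omega$ is the $C^1_{\rm loc}$ limit of the $\omega^n$. On $x_n+B_n$ the errors sum to at most $1$. Hence $\|\nabla\omega(t)\|_\infty\ge3e^{\gamma(t)}-1\ge e^{\gamma(t)}$ on every interval $[t_n,t_{n+1}]$. ∎
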